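\documentclass[10pt]{amsart}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\title[Sharp $C^0$-fragmentation in contact topology]{The sharp $C^0$-fragmentation property for contact homeomorphisms and diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rk}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Heis}{\mathbb{H}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\bCont}{\overline{\mathrm{Cont}}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\nm}[1]{\Vert #1\Vert_{C^0}}

\begin{document}

\begin{abstract}
We prove the $C^0$-fragmentation property, with a Lipschitz bound on the fragments, for contact homeomorphisms of every closed contact manifold, in every dimension. It follows that the group of contact homeomorphisms is locally contractible, that its identity component is simple, and that it has the automatic continuity property. In dimension three we prove the same fragmentation for smooth contactomorphisms, with smooth fragments. As a consequence, $C^0$-small contactomorphisms of a closed three-manifold are joined to the identity by $C^0$-small contact isotopies, the contact mapping class group is unchanged by $C^0$-completion, and every closed topological contact three-manifold has a unique smoothing.
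\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The $C^0$-fragmentation property on contact manifolds}

\subsubsection{The $C^0$-fragmentation for contact homeomorphisms}

To fragment a transformation is to write it as a product of transformations with small supports. The $C^0$ version of the problem asks for a bounded number of factors, all uniformly close to the identity, as soon as the transformation itself is. We study this problem on a closed connected cooriented contact manifold $(Y,\xi)$ of dimension $2n+1\geq3$, equipped with a Riemannian distance $d$. We write $\Cont(Y)$ for the group of coorientation-preserving contactomorphisms and $\Cont_0(Y)$ for the subgroup of those that are contact isotopic to the identity. Their closures in the homeomorphism group of $Y$ are denoted $\bCont(Y)$ and $\bCont_0(Y)$. The elements of $\bCont(Y)$ are the \emph{contact homeomorphisms}.

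A first reason to look for $C^0$-fragmentation is that it determines the local topology of these groups.

\begin{coro}\label{coro:lc}
The group $\bCont(Y)$ is locally contractible, and its identity component is the open subgroup $\bCont_0(Y)$. There is a constant $C>0$ such that every $\phi\in\bCont_0(Y)$ is the endpoint of a path $\{\phi_t\}$ of contact homeomorphisms with $\phi_0=\Id$ and
$$\sup_t\nm{\phi_t}\leq C\nm{\phi}.$$
\end{coro}

For the group of all homeomorphisms of a compact manifold, local contractibility and $C^0$-fragmentation are due to \v{C}ernavski\u{\i} \cite{Che} and to Edwards and Kirby \cite{EK}. Fathi \cite{Fat} treated measure-preserving homeomorphisms. For Hamiltonian diffeomorphisms of surfaces, $C^0$-fragmentation was proved by Entov, Polterovich and Py \cite{EPP}, with a H\"older bound by Seyfaddini \cite{Sey}, and with the optimal Lipschitz bound by Serraille \cite{Ser}, who asked what happens in higher dimensions. Partial results in symplectic dimension four are due to Alizadeh \cite{Ali} and to Atallah, Mak and Wu \cite{AMW}. Contact homeomorphisms have been studied by M\"uller and Spaeth \cite{MS}, Usher \cite{Ush}, Dimitroglou Rizell and Sullivan \cite{DRS}, and Serraille and Stojisavljevi\'c \cite{SS}, among others. As far as we know, neither fragmentation nor local path-connectedness was known for them on any closed contact manifold of dimension at least three. Our first theorem gives the Lipschitz form of fragmentation on all such manifolds.

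For a compact set $K$, let $\bCont_K$ be the closure of the group of contactomorphisms supported in $K$. For an open set $U$, let $\bCont_c(U)$ be the union of the groups $\bCont_K$ with $K\subset U$.

\begin{thm}\label{thm:homeo}
Let $(W_i)_{i=1}^m$ be an open covering of $Y$. There are compact sets $K_i\subset W_i$, a constant $C>0$ and a neighborhood $N$ of the identity in $\bCont(Y)$ such that every $\phi\in N$ can be written
$$\phi=\phi_1\circ\cdots\circ\phi_m,\qquad \phi_i\in\bCont_{K_i},\qquad \nm{\phi_i}\leq C\nm{\phi}.$$
The fragments $\phi_i$ depend continuously on $\phi$.
\end{thm}

The bound is sharp up to the constant, since $\nm{\phi}\leq\sum\nm{\phi_i}$. Theorem \ref{thm:homeo} also has algebraic consequences.

\begin{coro}\label{coro:alg}
\textup{(a)} The group $\bCont_0(Y)$ is simple.

\textup{(b)} Every homomorphism from $\bCont(Y)$ to a separable topological group is continuous.
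\end{coro}

\begin{rk}
The smooth group $\Cont_0(Y)$ is simple by a theorem of Rybicki \cite{Ryb}. Simplicity does not pass to $C^0$-closures in general: the group of compactly supported area-preserving homeomorphisms of the disk is not simple, by Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CHS}. Part \textup{(b)} is the contact analog of theorems of Rosendal \cite{Ros} and Mann \cite{Man}.
\end{rk}

Theorem \ref{thm:homeo} rests on an extension lemma, which lets us ``multiply'' a $C^0$-small map by a cut-off function. Here $\Heis$ is the standard contact $\R^{2n+1}$, with the metric fixed in Section \ref{sec:def}.

\begin{lemma}[Extension lemma for homeomorphisms]\label{lem:exthomeo}
Let $\sigma:\Heis\to[0,1]$ be a smooth function with compact support in an open set $O$, and let $\eta>0$. There are $\delta,C>0$ and a continuous map $\phi\mapsto T\phi\in\bCont_{\operatorname{supp}\sigma}$, defined on the topological embeddings $\phi:O\to\Heis$ that are uniform limits of contact embeddings and satisfy $\nm{\phi}\leq\delta$, such that for all $v\in O$:
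\begin{itemize}
\item[(i)] $d(T\phi(v),v)\leq C\sigma(v)\nm{\phi}$;
\item[(ii)] $T\phi(v)=\phi(v)$ if $\sigma=1$ on $B(v,\eta)$, or if $\phi=\Id$ on $B(v,\eta)\cap O$.
\end{itemize}
\end{lemma}

Near each point $v$, the map $T\phi$ is a product of boundedly many conjugates of $\phi^{\pm1}$, each shrunk by a factor comparable to $\sigma(v)$. Gluing a map to one of its conjugates by means of such products is an old idea; compare the wrapping arguments in \cite{Sie}. We organize the gluing in the manner of Gromov's theory of flexible sheaves \cite{Gro}, and let the scale decay as in Whitney's extension theorem. The point is that the number of factors stays bounded as the scale goes to zero.

\subsubsection{The $C^0$-fragmentation for contactomorphisms in dimension three}

The fragments of Theorem \ref{thm:homeo} need not be smooth, even when $\phi$ is. In dimension three we can make them smooth.

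\begin{thm}\label{thm:diffeo}
Let $\dim Y=3$ and let $(W_i)_{i=1}^m$ be an open covering of $Y$. There are a constant $C>0$ and a $C^0$-neighborhood $N$ of the identity in $\Cont(Y)$ such that every $\phi\in N$ can be written
$$\phi=\phi_1\circ\cdots\circ\phi_m,\qquad \nm{\phi_i}\leq C\nm{\phi},$$
where $\phi_i$ is the time-one map of a smooth contact isotopy with compact support in $W_i$.
\end{thm}

We do not assume that $\phi$ is isotopic to the identity, nor that $\xi$ is tight.

\begin{coro}\label{coro:smooth}
Let $\dim Y=3$. The subgroup $\Cont_0(Y)$ is $C^0$-open and $C^0$-closed in $\Cont(Y)$, and the map
$$\Cont(Y)/\Cont_0(Y)\longrightarrow\pi_0\bCont(Y)$$
is an isomorphism. There is a constant $C>0$ such that every $\phi\in\Cont_0(Y)$ is the time-one map of a smooth contact isotopy with $\sup_t\nm{\phi_t}\leq C\nm{\phi}$.
\end{coro}

The proof of Theorem \ref{thm:diffeo} adapts Kirby's torus trick \cite{Kir,EK}, with quotients of the Heisenberg group in place of tori. It also gives a smooth extension lemma.

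\begin{lemma}[Extension lemma in dimension three]\label{lem:extdiffeo}
Let $\dim Y=3$ and let $K$ be a compact subset of an open set $U\subset Y$. There are $\delta,C>0$ such that every contact embedding $\phi:U\to Y$ with $\nm{\phi}\leq\delta$ agrees on $K$ with a contactomorphism $\psi$ that has compact support in $U$ and satisfies $\nm{\psi}\leq C\nm{\phi}$.
\end{lemma}

Together, the two extension lemmas yield a contact version of Moise's theorem \cite{Moi}. A homeomorphism between contact manifolds is \emph{locally contact} if, near each point, it is a uniform limit of contact embeddings. A \emph{topological contact manifold} is a manifold with an atlas of charts in $\Heis$ whose transition maps are locally contact.

\begin{coro}\label{coro:moise}
\textup{(a)} Every locally contact homeomorphism between closed contact three-manifolds is a uniform limit of contactomorphisms.

\textup{(b)} Every closed topological contact three-manifold admits a smooth contact structure compatible with its atlas. This structure is unique up to contactomorphism.
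\end{coro}

\begin{rk}
We prove the smooth statements only in dimension three, where the classification of tight contact structures is available. We make no claim about Hamiltonian maps in higher dimensions. Our method cuts off dilations, and this is possible in contact geometry but not in symplectic geometry.
\end{rk}

\subsection{Organization of the paper}

Section \ref{sec:def} fixes notation and lists the classification results that we use. Section \ref{sec:coro} derives the corollaries. Section \ref{sec:frag} deduces Theorem \ref{thm:homeo} from Lemma \ref{lem:exthomeo}, and deduces Theorem \ref{thm:diffeo} and Lemma \ref{lem:extdiffeo} from a handle lemma. Section \ref{sec:ext} contains the gluing construction and the proof of Lemma \ref{lem:exthomeo}. The handle lemma is proved in Section \ref{sec:handle}.

\section{Some definitions and notations}\label{sec:def}

All contact maps preserve coorientations. For an embedding $\phi$ of a subset of a Riemannian manifold into that manifold, we put $\nm{\phi}=\sup_v d(v,\phi(v))$. This quantity is subadditive under composition and invariant under inversion. For maps whose domain and image lie in a fixed compact set, a change of metric changes it by a bounded factor. We write $\Cont_c(U)$ for the group of contactomorphisms with compact support in $U$, and $[a,b]=aba^{-1}b^{-1}$.

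The Heisenberg group $\Heis$ is $\R^n\times\R^n\times\R$ with
$$(x,y,z)(x',y',z')=\big(x+x',\,y+y',\,z+z'-\tfrac12(x\cdot y'-y\cdot x')\big),\qquad \alpha_0=dz+\tfrac12(x\cdot dy-y\cdot dx).$$
The left translations $L_b$ preserve $\alpha_0$. The dilations $D_s(x,y,z)=(sx,sy,s^2z)$ are group automorphisms with $D_s^*\alpha_0=s^2\alpha_0$. Distances in $\Heis$ are measured with the left-invariant metric $g_1=g_h+\alpha_0^2$, where $g_h=|dx|^2+|dy|^2$.

A contact vector field $V$ for a form $\alpha$ is determined by its Hamiltonian $\alpha(V)$, which can be any function. Given a function $\chi$, we denote by $V^\chi$ the contact vector field with Hamiltonian $\chi\,\alpha(V)$. It equals $V$ where $\chi$ is locally $1$, and vanishes where $\chi$ is locally $0$. By cutting off dilations and translations in this way, one can carry any compact subset of $\Heis$ into any nonempty open set by a compactly supported contact isotopy.

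A \emph{Darboux ball} is an open set contactomorphic to $\Heis$. It is standard that every point lies in arbitrarily small Darboux balls.

\medskip

In dimension three we use convex surface theory \cite{Gir91,Hon,Gei} and the following results.

\begin{itemize}
\item[(C1)] Let two tight contact structures on a compact three-manifold $P$ agree near $\partial P$. In each of the following cases they differ by a diffeomorphism equal to the identity near $\partial P$.
\begin{itemize}
\item $P$ is a ball \cite{Eli92}.
\item $P$ is a solid torus, and $\partial P$ is convex with two longitudinal dividing curves \cite[Proposition 4.3]{Hon}.
\item $P=T^2\times[0,1]$, each boundary component is convex with two dividing curves, the two slopes are equal, and both structures are minimally twisting \cite[Theorem 2.2]{Hon}. Here the isotopy classes are indexed by an integer, the holonomy, and twists along the torus permute them transitively. Minimally twisting means in this case that every convex torus parallel to the boundary has the same slope. An invariant neighborhood of a convex torus with two dividing curves has this property.
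\end{itemize}
\item[(C2)] Every tight contact structure on $\R^3$ is standard \cite{Eli93}, and every compactly supported contactomorphism of the standard $\R^3$ is isotopic to the identity through such maps \cite{Eli92,EM}.
\end{itemize}

\section{Proof of some consequences of the $C^0$-fragmentation property}\label{sec:coro}

We first collect what can be done inside one Darboux ball. Part (a) is Alexander's trick, part (c) is Anderson's trick \cite{And}, and part (d) follows Seyfaddini \cite[Lemma 3.2]{Sey}.

\begin{lemma}\label{lem:ball}
Let $B\cong\Heis$ be a Darboux ball in $Y$ and let $K\subset B$ be compact. There is a constant $C>0$ such that the following holds for all $\psi\in\bCont_K$.
\begin{itemize}
\item[(a)] The maps $\psi_t=D_t\psi D_t^{-1}$, completed by $\psi_0=\Id$, depend continuously on $\psi$ and $t\in[0,1]$, and $\nm{\psi_t}\leq Ct\nm{\psi}$.
\item[(b)] $\psi\in\bCont_0(Y)$.
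\item[(c)] $\psi$ is a commutator in $\bCont_c(B)$.
\item[(d)] If $\dim Y=3$ and $\psi$ is a contactomorphism, it is the time-one map of a contact isotopy with compact support in $B$, all of whose maps have norm at most $C\nm{\psi}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The supports of the $\psi_t$ stay in a fixed Euclidean ball, and $D_t$ is $t$-Lipschitz for the Euclidean metric.

(b) We may assume that $\psi$ is a contactomorphism. Cutting off the dilation flow gives $h_t\in\Cont_0(Y)$ equal to $D_t$ on $K$. Then $\psi\psi_t^{-1}=[\psi,h_t]$ lies in the normal subgroup $\Cont_0(Y)$, and it tends to $\psi$ as $t\to0$.

(c) After a conjugation, the sets $D_{2^{-j}}K$, $j\geq0$, are pairwise disjoint. Let $b\in\Cont_c(B)$ equal $D_{1/2}$ on a Euclidean ball centered at $0$ and containing $K$. The product $a=\prod_{j\geq0}b^j\psi b^{-j}$ converges in $\bCont_c(B)$, and $[a,b]=\psi$.

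(d) We may assume $\psi\neq\Id$. By (C2), there is a compactly supported contact isotopy $\theta_\tau$ from $\Id$ to $\psi$. Choose $s>0$ so small that $D_s\theta_\tau D_s^{-1}$ is supported in a set of diameter at most $\nm{\psi}$. Follow this isotopy from $\Id$ to $\psi_s$, and then follow $\psi_t$ for $s\leq t\leq1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:lc}]
Apply Theorem \ref{thm:homeo} to a covering by Darboux balls, and apply Lemma \ref{lem:ball}(a) to each fragment. This gives a homotopy $(\phi,t)\mapsto\phi_t$ from the constant map $\Id$ to the inclusion of $N$, with $\nm{\phi_t}\leq C\nm{\phi}$. Hence $\bCont(Y)$ is locally contractible.

By Lemma \ref{lem:ball}(b), $N\subset\bCont_0(Y)$. So this subgroup is open. It is the closure of a connected set, hence it is the identity component, and it is path-connected. Outside $N$ the norm $\nm{\phi}$ is bounded below, and any path has norm at most the diameter of $Y$. The estimate therefore holds on all of $\bCont_0(Y)$ with a larger constant.
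\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:alg}]
(a) Let $G$ be a normal subgroup of $\bCont_0(Y)$ containing some $g\neq\Id$. Choose a Darboux ball $B$ with $g(B)\cap B=\emptyset$. For $a,b\in\bCont_c(B)$ we have $[a,b]=[[a,g],b]\in G$. By Lemma \ref{lem:ball}(c), $G$ contains $\bCont_c(B)$. Any compact subset of a Darboux ball $B'$ can be moved into $B$ by an element of $\Cont_0(Y)$, so $G$ contains $\bCont_c(B')$. By Theorem \ref{thm:homeo}, $G$ contains a neighborhood of the identity. This neighborhood generates the connected group $\bCont_0(Y)$.

(b) We follow the scheme of \cite{Ros,Man}. Call a finite disjoint union of Darboux balls a \emph{cluster}. There is an integer $m$ such that $Y$ can be covered by $m$ clusters whose balls are as small as we wish. Indeed, cover $\Heis$ by the translates of a bounded Darboux ball under a lattice, and split them into finitely many disjoint families. Then apply $D_s$ with $s$ small, and use this covering in finitely many charts.

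By \cite[Proposition 2]{RS}, it suffices to prove the following. If $P$ is a symmetric subset of $\bCont(Y)$ and countably many translates $g_jP$ cover the group, then $P^{12m}$ is a neighborhood of the identity. By Baire's theorem, $P^2$ is dense in some neighborhood $N_0$ of the identity.

\emph{Claim.} Every cluster $W$ contains a cluster $W'$, with one ball in each ball of $W$, such that every $f\in\bCont_c(W')$ agrees on $W'$ with an element of $P^2\cap\bCont_c(W)$.

Choose pairwise disjoint candidates $W^{(j)}$ that shrink to a finite subset of $W$. Suppose that for every $j$, some $f_j\in\bCont_c(W^{(j)})$ agrees on $W^{(j)}$ with no element of $g_jP\cap\bCont_c(W)$. Then $\prod_jf_j\in\bCont_c(W)$ lies in none of the sets $g_jP$, which is absurd. So for some $j$, each $f\in\bCont_c(W^{(j)})$ agrees on $W^{(j)}$ with some $\tilde f\in g_jP\cap\bCont_c(W)$. The element $\widetilde{\Id}^{-1}\tilde f$ lies in $P^2$, which proves the claim.

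Apply the claim twice, to get $W''\subset W'\subset W$. Let $a,b\in\bCont_c(W'')$. Take $\tilde a\in P^2$ equal to $a$ on $W'$, and $\tilde b\in P^2\cap\bCont_c(W')$ equal to $b$ on $W''$. Then $[a,b]=[a,\tilde b]=[\tilde a,\tilde b]$. Lemma \ref{lem:ball}(c) now gives $\bCont_c(W'')\subset P^8$.

Assume that the balls of $W$ are so small that $\Cont_c(W)$ lies in the interior of $N_0$. Any compact $K\subset W$ is moved into $W''$ by an element of $\Cont_c(W)$, hence also by an element of $P^2$. Thus $\bCont_c(W)\subset P^{12}$. We conclude by applying Theorem \ref{thm:homeo} to a covering by $m$ such clusters.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:smooth}]
By Theorem \ref{thm:diffeo}, the subgroup $\Cont_0(Y)$ is $C^0$-open in $\Cont(Y)$, and hence closed. So $\Cont(Y)\cap\bCont_0(Y)=\Cont_0(Y)$, which is the injectivity of the map. It is surjective because $\Cont(Y)$ is dense and $\bCont_0(Y)$ is open.

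For the estimate, apply Theorem \ref{thm:diffeo} to a covering by relatively compact subsets of Darboux balls, and apply Lemma \ref{lem:ball}(d) to each fragment. Elements far from the identity are treated as in Corollary \ref{coro:lc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:moise}]
Let $h$ be a locally contact homeomorphism, defined on an open subset of a closed contact three-manifold. Call a compact set \emph{good} if $h$ is a uniform limit of contact embeddings on some neighborhood of it. Small compact sets are good. We show that the union of two good sets $A$ and $K$ is good.

Let $f_i\to h$ near $A$ and $g_i\to h$ near $K$. On a fixed neighborhood $U$ of $A\cap K$, the embeddings $g_i^{-1}f_i$ tend to the identity. Let $K_0\subset U$ be a compact neighborhood of $A\cap K$. Lemma \ref{lem:extdiffeo} gives $\psi_i\in\Cont_c(U)$ with $\psi_i\to\Id$ and $g_i\psi_i=f_i$ on $K_0$. Choose neighborhoods of $A$ and of $K$ whose intersection lies in $K_0$. The map $f_i$ on the first and the map $g_i\psi_i$ on the second glue to contact immersions that converge to $h$. On a smaller neighborhood of $A\cup K$, these immersions are injective on balls of a fixed radius. Since $h$ is injective, they are embeddings there for large $i$.

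So every compact subset of the domain is good. This proves (a), and with it the uniqueness in (b).

For existence, we argue by induction over finitely many compact sets, each contained in a chart. Suppose that a neighborhood $U$ of a compact set $A$ carries a compatible smooth contact structure. Let $K$ be compact in the domain of a chart $c$ with values in $\Heis\subset S^3$. Near $c(A\cap K)$, the map $h=c^{-1}$ with values in $U$ is a uniform limit of contact embeddings $f_i$. For large $j$, the map $h^{-1}f_j=\lim_if_i^{-1}f_j$ is as close to the identity as we wish.

By Lemma \ref{lem:exthomeo}, this map agrees on a fixed neighborhood of $c(A\cap K)$ with a $C^0$-small contact homeomorphism $\psi$, compactly supported in the chart. The new chart $\psi^{-1}c$ is compatible with the atlas. Near $A\cap K$ its inverse is $f_j$, so it defines there the same smooth contact structure as $U$. The two structures glue on a neighborhood of $A\cup K$.
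\end{proof}

\section{Proof of the $C^0$-fragmentation property}\label{sec:frag}

\subsection{Proof of Theorem \ref{thm:homeo}}

Choose compact sets $A_1,\dots,A_q$ covering $Y$ and Darboux balls $B_j$ with $A_j\subset B_j\subset W_{i(j)}$. Order them so that $i(j)$ is nondecreasing. Choose $\varepsilon>0$ and functions $\sigma_j$, with compact support in $B_j$, that equal $1$ on the $(q+1)\varepsilon$-neighborhood of $A_j$.

Lemma \ref{lem:exthomeo} provides continuous maps $T_j$ from a neighborhood of the identity in $\bCont(Y)$ to $\bCont_{\operatorname{supp}\sigma_j}$, with $\nm{T_j\phi}\leq C\nm{\phi}$. Taking $\eta$ small, we have $T_j\phi(v)=\phi(v)$ whenever $\sigma_j=1$ or $\phi=\Id$ on the ball of radius $\varepsilon$ about $v$. For $\phi$ close to the identity, define
$$\phi^{(0)}=\phi,\qquad \psi_j=T_j\phi^{(j-1)},\qquad \phi^{(j)}=\psi_j^{-1}\phi^{(j-1)}.$$
All these maps depend continuously on $\phi$, and their norms are at most a constant times $\nm{\phi}$. By induction, $\phi^{(j)}$ is the identity on the $(q+1-j)\varepsilon$-neighborhood of $A_1\cup\dots\cup A_j$. Hence $\phi=\psi_1\cdots\psi_q$. We let $\phi_i$ be the product of the $\psi_j$ with $i(j)=i$. \qed

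\subsection{Cell decompositions and the handle lemma}

In the rest of this section $\dim Y=3$. In $\Heis$, let $P^0$ be the origin, $P^1$ the $x$-axis and $P^2$ the plane $\{z=0\}$. Let $\Delta^k$ be the closed unit ball of $P^k$, with interior $\mathring\Delta^k$ in $P^k$. The axis $P^1$ is Legendrian, and the characteristic foliation of $P^2$ is radial.

\begin{lemma}[Handle lemma]\label{lem:handle}
Let $k\in\{0,1,2\}$, and let $O'\subset O$ be neighborhoods in $\Heis$ of $\partial\Delta^k$ and of $\Delta^k$. There are a compact set $K\subset O$, neighborhoods $O_1$ of $\Delta^k$ and $O_1'$ of $P^k\setminus\mathring\Delta^k$, and constants $\delta,C>0$ with the following property. For every contact embedding $\phi:O\to\Heis$ with $\nm{\phi}\leq\delta$ and $\phi=\Id$ on $O'$, there is a contactomorphism $\psi$ supported in $K$ such that
$$\psi=\phi\ \text{ on }O_1,\qquad \psi=\Id\ \text{ on }O_1',\qquad \nm{\psi}\leq C\nm{\phi}.$$
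\end{lemma}

We prove this lemma in Section \ref{sec:handle}. To apply it we need cells that look like the $P^k$. Call a compact $k$-disk in the interior of a $k$-cell \emph{standard} if some contact chart around it takes the disk to $\Delta^k$ and the cell into $P^k$. Points and Legendrian arcs are standard, by the neighborhood theorems.

\begin{lemma}\label{lem:cells}
The manifold $Y$ has cell decompositions of arbitrarily small mesh, with Legendrian edges, that have the following property. Given a neighborhood $N$ of the $1$-skeleton, we can move the $2$-cells by a $C^0$-small isotopy fixing the $1$-skeleton, so that each of them contains a standard disk whose complement in the cell lies in $N$.
\end{lemma}

\begin{proof}
Take a contact cell decomposition of small mesh in the sense of Giroux \cite{Gir02}; see \cite[Section 4]{Etn}. Its $1$-skeleton is Legendrian, its $3$-cells lie in Darboux balls, and $\xi$ has twisting $-1$ along the boundary of each $2$-cell. Remove a standard neighborhood of the $1$-skeleton contained in the interior of $N$. What remains of each $2$-cell can be perturbed to a convex disk with Legendrian boundary, whose dividing set is a single arc.

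By Giroux's flexibility theorem \cite{Gir91,Hon}, a further $C^0$-small perturbation gives this disk a characteristic foliation with three singularities: a radial source in the interior, and a saddle and a sink on the boundary. The interior of the disk is then the basin of the source, so its foliation is conjugate to that of $P^2$. A large round disk in this basin has its complement in $N$. It is standard because the characteristic foliation of a surface determines the germ of the contact structure along it \cite[Section 2.5]{Gei}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:diffeo} and Lemma \ref{lem:extdiffeo}}

\begin{proof}[Proof of Lemma \ref{lem:extdiffeo}]
Take a decomposition from Lemma \ref{lem:cells}, so fine that some union $\mathcal K$ of closed $3$-cells lies in $U$ and contains $K$ in its interior. We straighten $\phi$ along the skeleta of $\mathcal K$. The sets and constants chosen below do not depend on $\phi$.

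Let $k\leq2$, and suppose that $\phi^{(k)}$ is an embedding of a neighborhood of $\mathcal K$ that equals the identity on a fixed neighborhood $N$ of the $(k-1)$-skeleton. We start from $\phi^{(0)}=\phi$. In each $k$-cell choose a standard disk whose complement lies in $N$; for $k=2$ we first move the cells as in Lemma \ref{lem:cells}. Choose disjoint charts around these disks, each of which misses the $(k-1)$-skeleton and the other $k$-cells.

Apply Lemma \ref{lem:handle} in each chart, and let $\Psi_k$ be the product of the resulting maps. Then $\phi^{(k+1)}=\Psi_k^{-1}\phi^{(k)}$ is the identity on a fixed neighborhood of the $k$-skeleton, and its norm is at most a constant times $\nm{\phi}$.

Finally, $\phi^{(3)}$ is the identity near the boundary of each $3$-cell of $\mathcal K$, so it preserves that cell. Its restriction to the cell extends by the identity to a contactomorphism of $Y$. Let $\Psi_3$ be the product of these. Then $\psi=\Psi_0\Psi_1\Psi_2\Psi_3$ has the required properties.
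\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diffeo}]
Run the preceding proof with $K=U=Y$ and a fine decomposition. It writes $\phi$ as a product of a fixed number of contactomorphisms of norm at most $C\nm{\phi}$. Each is supported in a fixed compact subset of a Darboux ball contained in some $W_i$.

As in \cite{Ser}, we sort the factors according to $i$ using the identity $fg=g(g^{-1}fg)$. We have $\nm{g^{-1}fg}\leq\nm{f}+2\nm{g}$, and the support of $g^{-1}fg$ lies within distance $\nm{g}$ of that of $f$. The number of exchanges is bounded. So for $\nm{\phi}$ small the Lipschitz bound persists, and each factor keeps compact support in its Darboux ball. By (C2), each factor is contact isotopic to the identity inside its ball. Grouping the factors gives the $\phi_i$.
\end{proof}

\section{Proof of the extension lemma for homeomorphisms}\label{sec:ext}

\subsection{Preliminaries on words}

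In this section the dimension is arbitrary. We call a contact manifold $(X,\alpha)$ with a complete Riemannian metric \emph{uniform} if the following three conditions hold. The injectivity radius is positive. The curvature and $\alpha$ are bounded, together with each of their covariant derivatives. The function $|\alpha\wedge(d\alpha)^n|$ is bounded below by a positive constant.

A \emph{letter} on an open set $B\subset X$ is a contact embedding $e:B\to\Heis$. A \emph{word} on $B$ is an element of the free group generated by symbols $[e]$, one for each letter on $B$. Restriction to a smaller open set is a homomorphism of free groups. A letter is \emph{$L$-bounded} if $|De|\leq L$ and $|(De)^{-1}|\leq L$.

A family of letters $e_b$, one near each point $b$, cannot in general be glued to a single letter. The next proposition says that it can be glued to a word of bounded length.

\begin{prop}[Assembly]\label{prop:assembly}
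Let $X$ be uniform, let $A\subset X$, and let $0<\eta<r_0/2$. For each $b$ within distance $r_0$ of $A$, let $e_b$ be a letter on $B(b,r_0)$. Assume that $(De_b)^{-1}$ and each covariant derivative of $(b,v)\mapsto e_b(v)$ are bounded. Then there are $r,L>0$ and words $w_a$ on $B(a,r)$, for $a\in A$, such that:
\begin{itemize}
\item[(i)] $w_a$ is a product of at most $L$ symbols $[e]^{\pm1}$, whose letters are $L$-bounded and take values in $B(e_a(a),\eta)$;
\item[(ii)] $w_a$ and $w_{a'}$ have the same restriction to $B(a,r)\cap B(a',r)$;
\item[(iii)] if $e_b=e_a$ on $B(a,\eta)$ for all $b\in B(a,\eta)$, then $w_a=[e_a]$.
\end{itemize}
The constants $r$ and $L$ depend only on $\eta$, $r_0$ and the bounds on the data. If a second set of data (metric, form and letters) satisfies the same bounds and agrees with the first on an open set $V$, then its words can be chosen equal to $w_a$ at all $a$ with $B(a,\eta)\subset V$.
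\end{prop}

\begin{proof}
\textbf{Step 1: a cube of letters at each point.} Fix $\ell>0$, small compared with $\eta$ and with the convexity radius. Choose a maximal $\ell$-separated subset of $X$. Color its points with $m$ colors, so that points of the same color are more than $10\ell$ apart. A greedy coloring achieves this with $m$ depending only on the bounds.

Let $\mathcal B_j$ be the set of points of color $j$. Put $\chi_j=\sum_{c\in\mathcal B_j}\vartheta(d(\cdot,c)/\ell)$, where $\vartheta$ is a fixed smooth function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For $a\in A$, let $c_j(a)$ be the point of $\mathcal B_j$ at distance less than $4\ell$ from $a$, if there is one.

For $t\in[0,1]^m$, define points $b_0,\dots,b_m$ as follows. Start with $b_0=a$. If $c_j(a)$ exists, let $b_j$ be the point at time $t_j$ on the geodesic $[0,1]\to X$ from $b_{j-1}$ to $c_j(a)$. Otherwise let $b_j=b_{j-1}$. All these points lie in $B(a,4\ell)$. Write $b^a(t)=b_m$. We obtain a family of letters
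$$E^a=\big(e_{b^a(t)}\big)_{t\in[0,1]^m}\qquad\text{on }B(a,\ell).$$
We will substitute the function $\chi_j$ for the variable $t_j$, one variable at a time.

\medskip
\noindent\textbf{Step 2: substitution.} Let $E$ be a smooth family of letters on a ball $B$, depending on $(t_j,\dots,t_m)$. Write $\tau=t_j$, and leave the later variables implicit. The vector field
$$V_\tau=-(DE_\tau)^{-1}\partial_\tau E_\tau$$
on $B$ is contact, and $E_\tau(v(\tau))$ is constant along its trajectories $v(\tau)$.

Let $N_j$ be an integer and put $\tau_i=i/N_j$. Let $g_i$ be the flow of the cut-off field $V_\tau^{\chi_j}$ from time $\tau_i$ back to time $\tau_{i-1}$. For $N_j$ large in terms of the bounds on $E$, its trajectories have length less than $\ell/4m$. Then $E^{(i)}=E_{\tau_{i-1}}\circ g_i$ is a letter on the concentric ball whose radius is smaller by $\ell/4m$. On that ball we define
\begin{equation}\label{eq:subst}
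S_j[E]=[E_0]\prod_{i=1}^{N_j}\big([E_{\tau_{i-1}}]^{-1}[E^{(i)}]\big),
\end{equation}
with the factors ordered by increasing $i$. The symbols on the right are families of letters depending on $(t_{j+1},\dots,t_m)$. We extend $S_j$ to a homomorphism between the free groups generated by such families. It has the following properties.
\begin{itemize}
\item[(a)] If $\chi_j$ is constant on $B$, with value $c\in\{0,1\}$, then $S_j[E]=[E|_{t_j=c}]$. Indeed, $E^{(i)}=E_{\tau_{i-1}}$ if $c=0$, and $E^{(i)}=E_{\tau_i}$ if $c=1$. In both cases \eqref{eq:subst} telescopes.
\item[(b)] If $E$ does not depend on $t_j$, then $S_j[E]=[E]$.
\item[(c)] $S_j$ commutes with fixing the value of a later variable. It also commutes with restriction to a smaller ball, with any center.
\end{itemize}
The new families satisfy bounds that depend only on the bounds on $E$. We can therefore choose $N_1,\dots,N_m$ successively, independently of $a$, and form the word $S_m\cdots S_1[E^a]$ on $B(a,3\ell/4)$. Put $r=\ell/8$, and let $w_a$ be the restriction of this word to $B(a,r)$.

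The length of $w_a$ is at most $\prod_j(2N_j+1)$. Its letters take values in the union of the sets $e_b(B(a,\ell))$ with $b\in B(a,4\ell)$. This gives (i) when $\ell$ is small. Property (iii) follows from (b).

\medskip
\noindent\textbf{Step 3: the words agree.} Let $d(a,a')<2r$, and put $B=B(a,3\ell/8)\subset B(a',\ell)$. By (c), it suffices to show that $S_m\cdots S_1$ gives the same word when applied to $E^a|_B$ and to $E^{a'}|_B$.

If $c_j(a)$ and $c_j(a')$ both exist, they are equal. Let $J$ be the set of colors for which exactly one of them exists. For $j\in J$ we have $d(a,\mathcal B_j)\geq4\ell-\ell/4$, so $\chi_j=0$ on $B$. On the other hand, some point $c$ of the net, say of color $j_0$, lies within distance $\ell$ of $a$. Then $\chi_{j_0}=1$ on $B$, and $c_{j_0}(a)=c_{j_0}(a')=c$.

By (a) and (c), the two words depend only on the restrictions of the two families to the face
$$\{t_{j_0}=1\}\cap\{t_j=0\text{ for all }j\in J\}.$$
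On this face $b^a(t)=b^{a'}(t)$, because both constructions are at $c$ after step $j_0$, and their later steps coincide. This proves (ii).

\medskip
\noindent\textbf{Step 4: locality.} The numbers $\ell$, $m$ and $N_j$ depend only on $\eta$, $r_0$ and the bounds. The word $w_a$ depends only on the data and on the colored net in $B(a,10\ell)$.

Given a second set of data, keep the points of the first net that lie within distance $\eta/2$ of $\{a:B(a,\eta)\subset V\}$, together with their colors. Complete them greedily to a colored net for the second metric. By maximality of the first net, no new point falls within distance $10\ell$ of such a point $a$. This proves the last assertion.
\end{proof}

We now evaluate these words. Let $\phi$ be a topological embedding into $\Heis$ of an open set containing all the balls $B(e_a(a),2\eta)$, with $\nm{\phi}$ small. By degree theory, $\phi^{-1}$ is defined on the balls $B(e_a(a),\eta)$. For $w_a=[e^1]^{\epsilon_1}\cdots[e^l]^{\epsilon_l}$ as in (i), put
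$$w_a(\phi)=\big((e^1)^{-1}\phi^{\epsilon_1}e^1\big)\circ\cdots\circ\big((e^l)^{-1}\phi^{\epsilon_l}e^l\big).$$
Each factor moves points by at most $L\nm{\phi}$. So if $8L^2\nm{\phi}<r$, this map is defined on $B(a,r/2)$. Cancellations in the word do not change it. By (ii), the maps $w_a(\phi)$ glue to a map $w(\phi)$ defined near $A$, and
\begin{equation}\label{eq:eval}
d\big(w(\phi)(v),v\big)\leq L^2\nm{\phi}.
\end{equation}
The inverse words define an inverse of $w(\phi)$. If $\phi$ is a contact embedding, so is $w(\phi)$. On compact sets, $w(\phi)$ depends continuously on $\phi$. Finally, $w(\phi)(a)=a$ if $\phi=\Id$ on $B(e_a(a),\eta)$.

\subsection{Proof of Lemma \ref{lem:exthomeo}}

We may decrease $\eta$, so we assume that it is small and that $O$ contains the $2\eta$-neighborhood of $\operatorname{supp}\sigma$.

\medskip
\noindent\textbf{Step 1: the geometry defined by $\sigma$.} On $X=\{\sigma>0\}$ consider the contact form $\sigma^{-2}\alpha_0$ and the metric
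$$g_\sigma=\sigma^{-2}g_h+\sigma^{-4}\alpha_0^2\;\geq\;\sigma^{-2}g_1.$$
Around $b\in X$ use the chart $\nu_b=L_b\circ D_{\sigma(b)}$. We can write
$$\sigma(b\cdot D_sv)=\sigma(b)+s\,q(b,s,v),$$
where $q$ is smooth and $q(b,s,0)=0$. Hence, on a fixed ball about $0$, the functions
$$u_b=\sigma\circ\nu_b/\sigma(b)=1+q(b,\sigma(b),\cdot)$$
take values in $[1/2,2]$, and each of their derivatives is bounded independently of $b$. In the chart $\nu_b$, the form and the metric are $u_b^{-2}\alpha_0$ and $u_b^{-2}g_h+u_b^{-4}\alpha_0^2$. Therefore $X$ is uniform.

Let $e_b=L_b\circ\nu_b^{-1}$. This is the dilation of ratio $1/\sigma(b)$ centered at $b$. For $b=\nu_c(v')$ we compute
$$L_c^{-1}\circ e_b\circ\nu_c(v)=D_{\sigma(c)}v'\cdot D_{1/u_c(v')}\big(v'^{-1}v\big).$$
So the family $(e_b)$ satisfies the hypotheses of Proposition \ref{prop:assembly} with $A=X$. The bounds involve only the bounds on the functions $u_b$.

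\medskip
\noindent\textbf{Step 2: definition of $T$.} Let $w$ be the resulting family of words. For $\nm{\phi}$ small, $w(\phi)$ is a homeomorphism of $X$. Define $T\phi=w(\phi)$ on $X$, and $T\phi=\Id$ elsewhere.

Estimate \eqref{eq:eval} holds for $g_\sigma$, and $\sigma$ varies by at most a factor $2$ on small $g_\sigma$-balls. This gives (i), both for $T\phi$ and for its inverse. In particular $T\phi$ is a homeomorphism of $\Heis$. It depends continuously on $\phi$: this is true on each compact set $\{\sigma\geq\varepsilon\}$, and (i) controls the complement.

We have $e_a(a)=a$, and $e_b=\Id$ when $\sigma(b)=1$. So (ii) follows from parts (i) and (iii) of Proposition \ref{prop:assembly}.

\medskip
\noindent\textbf{Step 3: $T\phi$ is a limit of contactomorphisms.} By continuity of $T$, we may assume that $\phi$ is a contact embedding. Then $T\phi$ is smooth on $X$, but perhaps not along $\partial X$. We will cancel its singularities against those of a much smaller map.

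Fix a smooth nondecreasing function $\mu$ with $\mu(s)=s$ for $s\leq1$, with $\mu(s)=2$ for $s\geq3$, and with $\mu(s)\leq s$ everywhere. For $k\geq1$ put $\sigma_k=2^{-k}\mu(2^k\sigma)$. Then $\{\sigma_k>0\}=X$ and $\sigma_k\leq2^{1-k}$. Moreover $\sigma_k=\sigma$ on $V_k=\{\sigma<2^{-k}\}$.

With $s=\sigma_k(b)$ and $q=q(b,s,v)$, the function $u_b$ associated with $\sigma_k$ is
$$1+q\int_0^1\mu'\big(2^k\sigma(b)+t\,2^ks\,q\big)\,dt.$$
Since $2^ks\leq2$, these functions satisfy the bounds of Step 1 uniformly in $k$ and $b$. We choose the constants of Step 2 to suit $\sigma$ and all the $\sigma_k$ at once. We then obtain homeomorphisms $T_k\phi$ that are smooth and contact on $X$, equal the identity elsewhere, and satisfy
$$\nm{T_k\phi}\leq C2^{1-k}\nm{\phi}.$$

By the last assertion of Proposition \ref{prop:assembly}, we can arrange that $T_k\phi=T\phi$ on $\{\sigma<2^{-k-1}\}$. Then $(T_k\phi)^{-1}\circ T\phi$ is a smooth contactomorphism with compact support in $X$. It converges to $T\phi$ as $k\to\infty$. Hence $T\phi\in\bCont_{\operatorname{supp}\sigma}$. \qed

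\section{Proof of the handle lemma}\label{sec:handle}

Here $n=1$. We first wrap $\phi$ into a periodic map. We then cut off the periodic map very far away, with no control on the displacement there. Finally we compress $\Heis$ into a neighborhood of $\Delta^k$, which shrinks the uncontrolled part as much as we wish.

Let $\gamma=(1,0,0)$, and consider the subgroups
$$\Gamma_2=\langle(0,0,1)\rangle,\qquad \Gamma_1=\langle(0,1,0),(0,0,1)\rangle,\qquad \Gamma_0=\langle\gamma,\Gamma_1\rangle$$
of $\Heis$. Put $Q_k=\Gamma_k\backslash\Heis$. The coordinate projection $p:\Heis\to P^k$ descends to a proper map on $Q_k$. A thin tube around $\Delta^k$ embeds in $Q_k$.

\subsection{Periodic contactomorphisms}

\begin{prop}\label{prop:periodic}
Let $r'>0$, and let $\hat\phi$ be a sufficiently $C^0$-small contactomorphism of $Q_k$ with compact support in $\{|p|<r'\}$. Let $\tilde\phi$ be its lift to $\Heis$ that is close to the identity. Then $\tilde\phi$ is the time-one map of a contact isotopy that is supported in $\{|p|\leq r'\}$ and commutes with a finite-index subgroup of $\Gamma_k$.
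\end{prop}

\begin{proof}
All the contact manifolds below are tight, because they embed in quotients of $\Heis$.

\medskip
\noindent\textbf{Solid tori, and the case $k=2$.} Let $\theta$ be a compactly supported contactomorphism of an open solid torus whose universal cover is tight. We claim that for all large $N$, the compactly supported lift of $\theta$ to the $N$-fold cover is isotopic to the identity through compactly supported contactomorphisms.

Choose a compact solid torus $D\times S^1$ whose interior contains the support. The lift of $\theta$ to $D\times\R$ has bounded displacement. So in the $N$-fold cover, the disk $\theta(D\times0)$ lies in a ball $D\times[-c,c]$, away from its two ends. It agrees with $D\times0$ near the boundary, and it cuts this ball into two balls.

By (C1), the restriction of $\theta$ to a neighborhood of $D\times0$ extends to a contactomorphism $\theta_1$ supported in the interior of $D\times[-c,c]$. Both $\theta_1$ and $\theta_1^{-1}\theta$ have compact support in tight open balls. The claim follows from (C2). It contains the case $k=2$.

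\medskip
\noindent\textbf{Thickened tori, and the case $k=1$.} Use the coordinate $\zeta=z-xy/2$. Then $\alpha_0=d\zeta+x\,dy$, the group $\Gamma_1$ acts by integer translations of $(y,\zeta)$, and $Q_1=\R\times T^2$.

Let $I$ be a bounded open interval containing $0$, and let $\theta\in\Cont_c(I\times T^2)$. Call $\theta$ \emph{untwisted} if it has a lift to $I\times\R^2$ that is the identity near both ends. We claim that this lift is then the time-one map of a contact isotopy that is the identity near both ends and commutes with $N\Gamma_1$, for some $N$.

Let $c$ be an integer larger than the displacement of the lift. Pass to the cover in which $\zeta$ has period $4c$. The image under $\theta$ of the annulus $\Sigma=\{\zeta=0\}$ lies in the solid torus $V=\{x\in\overline I,\ |\zeta|\leq c\}$, and agrees with $\Sigma$ near its boundary. It is incompressible and its boundary curves are longitudes, so it cuts $V$ into two solid tori.

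Let $V_\pm$ be the two halves of $V$ cut out by $\Sigma$. Use $\theta$ near $\Sigma$ and the identity near $\partial V$ to identify $\partial V_\pm$ with the boundaries of these two solid tori. Since $\theta$ is untwisted, meridians go to meridians, so the identifications extend to diffeomorphisms. The contact vector field $x\partial_x+(\zeta\mp c/2)\partial_\zeta$ is transverse to the rounded boundary of $V_\pm$. Its dividing set consists of the two longitudes $\{\zeta=\pm c/2\}$.

By (C1), there is a contactomorphism $\theta_1$, supported in the interior of $V$, that equals $\theta$ near $\Sigma$. Now $\theta_1$ and $\theta_1^{-1}\theta$ have compact support in open solid tori whose cores are $y$-circles. The previous claim applies to both in a cover that unwraps $y$. This proves the claim, and with it the case $k=1$.

\medskip
\noindent\textbf{The case $k=0$.} We have $\gamma(x,y,\zeta)=(x+1,y,\zeta-y)$ and $Q_0=Q_1/\langle\gamma\rangle$. For a function $h$ of $x$, define the \emph{shear}
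$$\tau_h(x,y,\zeta)=\big(x,\ y+h'(x),\ \zeta+h(x)-xh'(x)\big).$$
Shears preserve $\alpha_0$. They satisfy $\tau_h\tau_g=\tau_{h+g}$ and $\gamma^{-1}\tau_h\gamma=\tau_{h(\cdot+1)}$, and the elements of $\Gamma_1$ are shears. Every $\theta\in\Cont_c(I\times T^2)$ is the product of a shear compactly supported in $I\times T^2$ and an untwisted map. To see this, take $h$ equal to $0$ near the left end of $I$, and affine with suitable integer coefficients near the right end.

Perturb the torus $\{x=0\}$ to a convex torus $T$ with two dividing curves. Choose an invariant neighborhood $T\times[-1,1]\subset\{|x|<1/4\}$. If $\hat\phi$ is small, then $\hat\phi|_T$ takes values in $T\times(-1,1)$ and is homotopic there to the inclusion. So $\hat\phi(T)$ cuts the neighborhood into two products \cite{Wal}. These can be parametrized by $T\times[-1,0]$ and $T\times[0,1]$, using $\hat\phi$ near $T$ and the identity near $T\times\{\pm1\}$. Both are minimally twisting, since they lie in the invariant neighborhood. By (C1), there is a contactomorphism $\theta'$, supported in $T\times(-1,1)$, that equals $\hat\phi$ near $T$.

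The lift of $\hat\phi$ to $Q_1$ is therefore
$$\prod_{j\in\Z}\gamma^j\theta'\gamma^{-j}\;\circ\;\prod_{j\in\Z}\gamma^j\theta''\gamma^{-j},$$
where $\theta''$ is supported between $T$ and $\gamma T$. Both $\theta'$ and $\theta''$ are supported in $I\times T^2$, with $I=(-1/4,5/4)$.

Split each of the two products according to the parity of $j$. In each of the four resulting products the slabs $\gamma^j(I\times T^2)$ are disjoint. Write $\theta'$ and $\theta''$ as shears times untwisted maps, apply the previous claim, and lift to $\Heis$. We get
$$\tilde\phi=F_1,\qquad\text{where}\qquad F_t=\tau_{h_1}G_{1,t}\,\tau_{h_2}G_{2,t}\,\tau_{h_3}G_{3,t}\,\tau_{h_4}G_{4,t}.$$
Here each $G_{i,t}$ is a contact isotopy that starts at the identity and commutes with $\langle\gamma^2,N\Gamma_1\rangle$. Each shear $\tau_{h_i}$ covers a diffeomorphism of $Q_1/\langle\gamma^2\rangle$, so it normalizes $\langle\gamma^2,\Gamma_1\rangle$.

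Let $\Gamma'$ be a characteristic finite-index subgroup of $\langle\gamma^2,\Gamma_1\rangle$ contained in $\langle\gamma^2,N\Gamma_1\rangle$. Then $F_t$ normalizes $\Gamma'$. The induced automorphism of $\Gamma'$ is independent of $t$, and it is trivial for $t=1$. So every $F_t$ commutes with $\Gamma'$. In particular the shear $F_0=\tau_h$ commutes with some $\gamma^M$, $M>0$, which means that $h$ is $M$-periodic. The isotopy $\tau_{th}$ therefore commutes with $\langle\gamma^M,\Gamma_1\rangle$. Following it by $F_t$ gives the required isotopy.
\end{proof}

\subsection{Compressing the Heisenberg group}

\begin{lemma}\label{lem:compress}
Let $O$ be a neighborhood of $\Delta^k$ and let $0<r'<1$. There is a contact embedding $\kappa:\Heis\to O$, with relatively compact image, such that:
\begin{itemize}
\item[(i)] $\kappa=\Id$ on a neighborhood of $\Delta^k$;
\item[(ii)] $|D\kappa|$ is bounded and tends to $0$ at infinity;
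\item[(iii)] $\kappa(\{|p|\leq r'\})$ misses a neighborhood of $P^k\setminus\mathring\Delta^k$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose an open ellipsoid $\Omega$, centered at $0$ and with the coordinate axes as its axes, such that $\Delta^k\subset\Omega$ and $\overline\Omega\subset O$. Its boundary $S$ is transverse to the dilation flow. Identify $\Heis\setminus\{0\}$ with $S\times\R$ by $(q,t)\mapsto D_{e^t}q$. Then
$$e^{-2t}\alpha_0=u\,dt+\beta,$$
where $u=2z|_S$ and $\beta=\alpha_0|_S$.

The contact condition says that $\Theta=u\,d\beta+\beta\wedge du$ is an area form on $S$. Define a vector field $V$ and a function $c$ by $\iota_V\Theta=\beta$ and $d\beta=c\,\Theta$. Then $\beta(V)=0$ and $\iota_Vd\beta=c\beta$. Since $du\wedge\beta=V(u)\Theta$, we also have $V(u)=cu-1$. Let $\varphi^\tau$ be the flow of $uV$. The Lie derivatives of $\beta$ and $u$ along $uV$ are $cu\,\beta$ and $(cu-1)u$. Hence there are positive functions $G_\tau$ with
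$$(\varphi^\tau)^*\beta=G_\tau\beta,\qquad(\varphi^\tau)^*u=e^{-\tau}G_\tau u.$$

Choose a smooth function $f$ with $f(t)=t$ for $t\leq0$, with $0<f'\leq1$, and with $f'$ a constant multiple of $t^{-2}$ for large $t$. Arrange that $\sup f$ is so small that $S\times[0,\sup f]\subset O$. Define $\kappa(0)=0$ and
$$\kappa(q,t)=\big(\varphi^{\log f'(t)}(q),\ f(t)\big).$$
The identities above give $\kappa^*(u\,dt+\beta)=G_{\log f'(t)}(u\,dt+\beta)$. So $\kappa$ is a contact embedding. It is the identity on $\Omega$, which proves (i).

For $t\geq0$ we have $|\log f'(t)|=O(\log(2+t))$, and $|D\varphi^\tau|\leq e^{C|\tau|}$. So, for a product metric on $S\times\R$, the derivative of $\kappa$ grows at most polynomially in $t$. On the other hand, $g_1$ is at least a constant times $e^{2t}$ times this product metric. This proves (ii).

Property (iii) is vacuous for $k=0$, so let $k\geq1$. The set $S\cap P^k$ lies in the circle $\{u=0\}$, and $V(u)=-1$ along this circle. Using flow boxes of $V$, we find arbitrarily small neighborhoods $N$ of $S\cap P^k$ in $S$ with $\varphi^\tau(N)\subset N$ for all $\tau\geq0$. Choose $N$ so that $|p|>1$ on it.

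Suppose that $\kappa(q,t)\in N\times[0,\infty)$. Then $t\geq0$, and $q\in N$ because $\log f'\leq0$. Hence $|p|>1$ at $(q,t)$. So $\kappa(\{|p|\leq r'\})$ misses
$$\big(\Omega\cap\{|p|>r'\}\big)\cup\big(N\times[0,\infty)\big).$$
This set is a neighborhood of $P^k\setminus\mathring\Delta^k$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:handle}}

We may assume that $\phi\neq\Id$. Choose $0<r<r'<1$ such that $O'$ is a neighborhood of $\{v\in P^k:r\leq|v|\leq1\}$.

\medskip
\noindent\textbf{Step 1: wrapping.} Let $A=\{|p|\leq1\}$, a compact subset of $Q_k$. Let $\chi$ be a cut-off function supported in a thin tube around $P^k$ and equal to $1$ in a thinner one. Near $A$, define
$$\pi(b)=p(b)+\chi(b)\big(b-p(b)\big).$$
If the tube is thin enough, $\pi$ maps $A$ into the interior of $O$, and maps $\{r\leq|p|\leq1\}$ into the interior of $O'$.

Let $e_b$ be the local left translation from $Q_k$ to $\Heis$ that takes $b$ to $\pi(b)$. It does not depend on the lift of $b$ used to define it, and it is the identity for $b$ near $\Delta^k$. Apply Proposition \ref{prop:assembly} with $\eta$ small, and evaluate the words on $\phi$. The result is the identity on $\{r\leq|p|\leq1\}$, so it extends by the identity to a contactomorphism $\hat\phi$ of $Q_k$. This map is supported in $\{|p|\leq r\}$, equals $\phi$ on a fixed neighborhood of $\Delta^k$, and satisfies $\nm{\hat\phi}\leq L^2\nm{\phi}$.

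\medskip
\noindent\textbf{Step 2: cutting off far away.} By Proposition \ref{prop:periodic}, the lift $\tilde\phi$ is the time-one map of a contact vector field $V_t$ supported in $\{|p|\leq r'\}$. This field is invariant under a group acting cocompactly on that set, so its Hamiltonian is bounded in $C^1$.

Let $\chi_R:\Heis\to[0,1]$ have compact support, equal $1$ on $B(0,R)$, and satisfy $|d\chi_R|\leq1$. The fields $V_t$ and $V_t^{\chi_R}$ are bounded by a constant $\Lambda$, which depends on $\phi$ but not on $R$. Let $\psi_R$ be the time-one map of $V_t^{\chi_R}$. It has compact support in $\{|p|\leq r'\}$, and it equals $\tilde\phi$ on $B(0,R-\Lambda)$. The trajectory of any other point has length at most $\Lambda$ and stays outside $B(0,R-2\Lambda)$.

\medskip
\noindent\textbf{Step 3: compressing.} Let $\kappa$ be given by Lemma \ref{lem:compress}; it does not depend on $\phi$. Put $\psi=\kappa\psi_R\kappa^{-1}$, extended by the identity. This is a smooth contactomorphism supported in $K=\overline{\kappa(\Heis)}$. For $\nm{\phi}$ small and $R$ large, it equals $\phi$ on a fixed neighborhood of $\Delta^k$, by part (i) of that lemma. It is the identity on a fixed neighborhood of $P^k\setminus\mathring\Delta^k$, by part (iii). Finally,
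$$\nm{\psi}\leq\max\Big(L^2\nm{\phi}\,\sup_{\Heis}|D\kappa|,\ \ \Lambda\sup_{\Heis\setminus B(0,R-2\Lambda)}|D\kappa|\Big).$$
By part (ii), the second term is smaller than the first when $R$ is large. So the lemma holds with $C=L^2\sup|D\kappa|$. \qed

\begin{thebibliography}{AMW25}

\bibitem[Ali24]{Ali} H.~Alizadeh, \emph{Hamiltonian fragmentation in dimension four with application to spectral estimators}, J. Topol. Anal. (2024).

\bibitem[And58]{And} R.~D.~Anderson, \emph{The algebraic simplicity of certain groups of homeomorphisms}, Amer. J. Math. \textbf{80} (1958), 955--963.

\bibitem[AMW25]{AMW} M.~Atallah, C.~Y.~Mak, W.~Wu, \emph{$C^0$-rigidity of the Hamiltonian diffeomorphism group of symplectic rational surfaces}, arXiv:2508.20285.

\bibitem[Che69]{Che} A.~V.~\v{C}ernavski\u{\i}, \emph{Local contractibility of the group of homeomorphisms of a manifold}, Mat. Sb. \textbf{79} (1969), 307--356.

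\bibitem[CHS24]{CHS} D.~Cristofaro-Gardiner, V.~Humili\`ere, S.~Seyfaddini, \emph{Proof of the simplicity conjecture}, Ann. of Math. \textbf{199} (2024), 181--257.

\bibitem[DRS24]{DRS} G.~Dimitroglou Rizell, M.~Sullivan, \emph{$C^0$-limits of Legendrian knots}, Trans. Amer. Math. Soc. Ser. B \textbf{11} (2024).

\bibitem[EK71]{EK} R.~D.~Edwards, R.~C.~Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. \textbf{93} (1971), 63--88.

\bibitem[Eli92]{Eli92} Y.~Eliashberg, \emph{Contact 3-manifolds twenty years since J.~Martinet's work}, Ann. Inst. Fourier \textbf{42} (1992), 165--192.

\bibitem[Eli93]{Eli93} Y.~Eliashberg, \emph{Classification of contact structures on $\R^3$}, Int. Math. Res. Not. (1993), 87--91.

\bibitem[EM21]{EM} Y.~Eliashberg, N.~Mishachev, \emph{The space of tight contact structures on $\R^3$ is contractible}, arXiv:2108.09452.

\bibitem[EPP12]{EPP} M.~Entov, L.~Polterovich, P.~Py, \emph{On continuity of quasimorphisms for symplectic maps}, Progr. Math. \textbf{296} (2012), 169--197.

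\bibitem[Etn06]{Etn} J.~Etnyre, \emph{Lectures on open book decompositions and contact structures}, Clay Math. Proc. \textbf{5} (2006), 103--141.

\bibitem[Fat80]{Fat} A.~Fathi, \emph{Structure of the group of homeomorphisms preserving a good measure on a compact manifold}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{13} (1980), 45--93.

\bibitem[Gei08]{Gei} H.~Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem[Gir91]{Gir91} E.~Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. \textbf{66} (1991), 637--677.

\bibitem[Gir02]{Gir02} E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM Beijing, Vol. II (2002), 405--414.

\bibitem[Gro86]{Gro} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Hon00]{Hon} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. \textbf{4} (2000), 309--368.

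\bibitem[Kir69]{Kir} R.~C.~Kirby, \emph{Stable homeomorphisms and the annulus conjecture}, Ann. of Math. \textbf{89} (1969), 575--582.

\bibitem[Man16]{Man} K.~Mann, \emph{Automatic continuity for homeomorphism groups and applications}, Geom. Topol. \textbf{20} (2016), 3033--3056.

\bibitem[Moi52]{Moi} E.~E.~Moise, \emph{Affine structures in 3-manifolds V}, Ann. of Math. \textbf{56} (1952), 96--114.

\bibitem[MS15]{MS} S.~M\"uller, P.~Spaeth, \emph{Topological contact dynamics I: symplectization and applications of the energy-capacity inequality}, Adv. Geom. \textbf{15} (2015).

\bibitem[Ros08]{Ros} C.~Rosendal, \emph{Automatic continuity in homeomorphism groups of compact 2-manifolds}, Israel J. Math. \textbf{166} (2008), 349--367.

\bibitem[RS07]{RS} C.~Rosendal, S.~Solecki, \emph{Automatic continuity of homomorphisms and fixed points on metric compacta}, Israel J. Math. \textbf{162} (2007), 349--371.

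\bibitem[Ryb10]{Ryb} T.~Rybicki, \emph{Commutators of contactomorphisms}, Adv. Math. \textbf{225} (2010), 3291--3326.

\bibitem[Ser24]{Ser} B.~Serraille, \emph{The sharp $C^0$-fragmentation property for Hamiltonian diffeomorphisms and homeomorphisms on surfaces}, arXiv:2403.15767.

\bibitem[SS24]{SS} B.~Serraille, V.~Stojisavljevi\'c, \emph{On certain $C^0$-aspects of contactomorphism groups}, preprint, 2024.

\bibitem[Sey13]{Sey} S.~Seyfaddini, \emph{$C^0$-limits of Hamiltonian paths and the Oh--Schwarz spectral invariants}, Int. Math. Res. Not. (2013), 4920--4960.

\bibitem[Sie72]{Sie} L.~C.~Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. \textbf{47} (1972), 123--163.

\bibitem[Ush21]{Ush} M.~Usher, \emph{Local rigidity, contact homeomorphisms, and conformal factors}, Math. Res. Lett. \textbf{28} (2021).

\bibitem[Wal68]{Wal} F.~Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. \textbf{87} (1968), 56--88.

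\end{thebibliography}

\end{document}
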